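\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Kl}{Kl}
\DeclareMathOperator{\tr}{tr}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Ff}{\mathbf{F}}
\newcommand{\Zz}{\mathbf{Z}}
\newcommand{\Qq}{\mathbf{Q}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lap}{\lessapprox}

\begin{document}

\title{Kloosterman sums over primes, twisted multiplicativity and decoupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove unconditionally that the sum of the Kloosterman sums $\Kl_2(mk^2;p)$ over primes $p\le x$ cancels, with a power saving, for all but an arbitrarily small proportion of the integers $k\le x^{\eps}$, however small $\eps>0$ is. The main ingredient is a power saving for general twisted-multiplicative functions over moduli with three factors. It rests on a decoupling inequality for tensor products of Hilbert spaces.
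\end{abstract}

\maketitle

\section{Introduction}

An exponential sum modulo a prime is well understood when its frequency runs over all residue classes, and poorly understood when the frequency stays small and the modulus varies. Kowalski and Soundararajan~\cite{KS} used twisted multiplicativity to save powers of $\log x$ in sums over moduli $q\le x$, and asked for general conditions under which one can save a power of~$x$. We give such a condition, for suitably factorable moduli and at the cost of a very short average over the frequency. For Kloosterman sums, this is enough to reach the primes.

\subsection{Kloosterman sums to prime moduli}

Put
$$
\Kl_2(n;q)=\frac1{\sqrt q}\sum_{\substack{y\bmod q\\(y,q)=1}}e\Bigl(\frac{ny+\bar y}{q}\Bigr).
$$
Weil's bound gives $|\Kl_2(n;q)|\le\tau(q)$. Katz's horizontal Sato--Tate conjecture implies that $\sum_{p\le x}\Kl_2(n;p)=o(\pi(x))$ for fixed $n\ne0$, but this is not known for any~$n$. On average over $n$, the usual methods need a range of length at least about $x^{1/2}$. We replace $1/2$ by an arbitrary positive exponent.

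\begin{theorem}\label{th-main}
Let $m\ne0$ be an integer, and let $0<\eps\le1/4$ and $\eta>0$. There exists $\delta=\delta(\eps,\eta)>0$ such that, for large $x$, all but at most $\eta x^\eps$ positive integers $k\le x^\eps$ have the following properties.

\emph{(1)} We have
$$
\Bigl|\sum_{p\le x}\Kl_2(mk^2;p)\Bigr|\le x^{1-\delta}.
$$

\emph{(2)} For every $j\ge1$, the same bound holds for the sum over squarefree $q\le x$ with exactly $j$ prime factors. Moreover
$$
\Bigl|\sum_{q\le x}\mu(q)\Kl_2(mk^2;q)\Bigr|\le x^{1-\delta}.
$$
\end{theorem}

In particular, the mean of $|\sum_{p\le x}\Kl_2(mk^2;p)|$ over $k\le x^\eps$ is $o(\pi(x))$. The parameter $k$ is the natural frequency: if, as in~\cite{KS}, we write
$$
W_f(k;q)=\frac1{\sqrt q}\sum_{y\bmod q}e\Bigl(\frac{kf(y)}q\Bigr),
$$
then $\Kl_2(mk^2;p)=W_f(k;p)$ for $f(y)=my+1/y$ and $p\nmid k$. The theorem does not settle the problem for any individual~$k$.

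\subsection{Sums of twisted-multiplicative functions}

Given complex numbers $V(t;p)$ for primes $p$ and $t\in\Ff_p^\times$, define $V(t;q)$ for squarefree $q$ and $(t,q)=1$ by
$$
V(t;q_1q_2)=V(t\bar q_2;q_1)V(t\bar q_1;q_2),\qquad V(t;1)=1.
$$
In all other cases put $V(t;q)=0$.

\begin{definition}\label{def}
The function $V$ is \emph{dissociated} if there are an integer $M\ge1$ and constants $M_1,M_2,\ldots$ such that $|V(t;p)|\le M$ and
\begin{equation}\label{eq-diss}
\Bigl|\sum_{t\in\Ff_p^\times}\prod_{i=1}^nV_i(s_it;p)\Bigr|\le M_n\sqrt p
\end{equation}
whenever each $V_i$ is $V$ or $\overline V$, and $s_1,\ldots,s_n\in\Ff_p^\times$ satisfy $s_1^M\ne s_i^M$ for all $i\ge2$.
\end{definition}

Kloosterman sums are dissociated, and so are the sums $W_f$ for the Sidon--Morse polynomials $f$ of~\cite{KS}, of any degree at least~$3$ (Proposition~\ref{pr-diss}). Some condition of this kind is needed, since $V(t;p)=e(t/p)$ gives $V(k;q)=e(k/q)$.

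For $0<\theta\le1/100$, let $\mathcal K_\theta$ be the set of positive integers having a prime factor in each of the intervals $(x^{\theta^4},x^{\theta^3}]$ and $(x^{\theta^2},x^\theta]$. By an upper-bound sieve, it contains all but $O(\theta K)$ of the integers up to $K$, if $K\ge x^\theta$ and $x$ is large. Let $\mathcal Q_\theta$ be the set of integers $q\le x$ of the form
$$
q=abc,\qquad x^{30\theta}\le a,b,c\le x^{1/2}.
$$

\begin{theorem}\label{th-three}
For $0<\theta\le 1/100$ there exists $\delta=\delta(\theta)>0$ with the following property. If $V$ is dissociated, $1\le K\le x$, and the coefficients $|\xi_k|\le1$ are supported on $\mathcal K_\theta$, then
$$
\sum_{q\in\mathcal Q_\theta}\Bigl|\sum_{k\le K}\xi_kV(k;q)\Bigr|\ll Kx^{1-\delta}.
$$
The implied constant depends only on $\theta$ and on the constants in Definition~\ref{def}.
\end{theorem}

Thus, for any bounded coefficients $\beta_q$ supported on $\mathcal Q_\theta$, there is a power saving in $\sum_q\beta_qV(k;q)$ for all but $O(\theta x^\theta)$ integers $k\le x^\theta$. For example, $q$ may run over products of three primes of size $x^{1/3}$.

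\subsection{A decoupling inequality}

Theorem~\ref{th-three} depends on the following result, which has no arithmetic content. All probability spaces in this paper are finite.

\begin{theorem}\label{th-dec}
Let $\cH_1,\cH_2$ be finite-dimensional Hilbert spaces, and put $D=\dim(\cH_1\otimes\cH_2)$. Let $T$ be a linear map of norm at most $1$ from $\cH_1\otimes\cH_2$ to a Hilbert space. Let $(u,v)$ be a random pair of vectors of norm at most $1$ in $\cH_1\times\cH_2$, and let $(u',v')$ be an independent copy. Then for every integer $J\ge1$,
$$
\E\|T(u\otimes v)\|^2\le4(D\Phi^J)^{2^{-J-2}},\qquad\text{where}\quad
\Phi=\bigl(\E\|T(u\otimes v')\|^{2^J}\bigr)^{2^{-J}}.
$$
\end{theorem}

No independence between $u$ and $v$ is assumed. In our application they are products of exponential sums modulo $a$ and modulo $b$, whose joint distribution we cannot compute. The theorem allows us to freeze one of them and vary the other.

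\subsection{Previous work}

The study of absolute values of twisted-multiplicative functions goes back to Hooley~\cite{Ho} and Fouvry--Michel~\cite{FM1}; see~\cite{KS} for polynomial phases and Xi~\cite{Xi} for sharp orders of magnitude for Kloosterman sums. Cancellation over primes is known for cubic Gauss sums~\cite{HBP} and Sali\'e sums~\cite{DFI}, thanks to bilinear estimates that have no known analogue for Kloosterman sums.

Fouvry and Michel~\cite{FM2} used the Kuznetsov formula to show that Kloosterman sums have level of distribution $1/2$, and deduced sign changes at almost primes. Later improvements are surveyed by Li and Zhong~\cite{LZ}, who obtain cancellation in $\Kl_2(1;q)$ against special weights supported on products of one very small prime and two nearly equal primes. Drappeau and Maynard~\cite{DM} obtained cancellation over primes assuming the existence of exceptional characters. For averages over the frequency, see~\cite{Sh} and~\cite{FKMRRS}. We know of no earlier unconditional result over primes with an average of length~$x^\eps$.

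Several of our tools come from elsewhere. The regrouping of variables after the Cauchy--Schwarz inequality in Section~\ref{sec-unbal} is standard in the refutation of random systems of ternary parity constraints (see~\cite{BM}). Theorem~\ref{th-dec} was suggested by entropy proofs of de Finetti theorems, such as~\cite{BH}. Lemma~\ref{lm-DR} is a lemma of Datta and Renner~\cite{DR}, with the geometric mean introduced by Regula, Lami and Datta~\cite{RLD}. Section~\ref{sec-bal} shares with~\cite{LZ} the idea of eliminating two nearly equal factors and finding cancellation modulo the third.

\subsection*{Outline of the paper}
Section~\ref{sec-dec} proves Theorem~\ref{th-dec}. Section~\ref{sec-prelim} contains the input from algebraic geometry and automorphic forms. In Section~\ref{sec-main} we deduce Theorem~\ref{th-main} from Theorem~\ref{th-three}. Section~\ref{sec-three} reduces the latter to two propositions, which are proved in Sections~\ref{sec-unbal} and~\ref{sec-bal}. Section~\ref{sec-rem} discusses the limits of the method.

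Throughout, $x$ is large, and $n\sim N$ means $N\le n<2N$. We write $U\lap W$ if $U\ll_\rho x^\rho W$ for every $\rho>0$, and we use the divisor bound freely. We denote by $P^+(n)$ the largest prime factor of $n$, with $P^+(1)=1$.

\section{Decoupling: proof of Theorem~\ref{th-dec}}\label{sec-dec}

\begin{lemma}\label{lm-DR}
Let $\rho,\sigma$ be positive semidefinite matrices with $\tr\sigma=1$, and let $\tau>0$. There is a matrix $0\le Q\le1$ such that $Q\sigma Q\le\rho/\tau$ and $\tr(\rho(1-Q))\le\tau$.
\end{lemma}

\begin{proof}
Put $\omega=\rho+\tau\sigma$. Restricting to its range, we may assume that $\omega$ is invertible. Let
$$
Q=\omega^{-1/2}(\omega^{1/2}\rho\,\omega^{1/2})^{1/2}\omega^{-1/2}.
$$
Then $Q\omega Q=\rho$, which gives the first inequality. Since $\rho\le\omega$ and the square root is operator monotone, we have $Q\le1$ and
$$
\tr(\omega Q)=\tr\bigl((\rho^{1/2}\omega\rho^{1/2})^{1/2}\bigr)\ge\tr\rho.
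$$
Hence $\tr(\rho(1-Q))\le\tr(\omega(1-Q))\le\tau$.
\end{proof}

We now prove the theorem. Write $\E\|T(u\otimes v)\|^2=4\beta$, and assume that $\beta>0$. For $n=2^j$ put $u_n=u^{\otimes n}$, $v_n=v^{\otimes n}$ and $w_n=u_n\otimes v_n$. View $T_n=(T^*T)^{\otimes n}$ as an operator on $\cH_1^{\otimes n}\otimes\cH_2^{\otimes n}$.

We construct self-adjoint operators $U_j$ on these spaces, for $0\le j\le J$, such that $U_j=T_nR_j$ with $\|R_j\|\le1$, and
\begin{equation}\label{eq-corr}
\E|\langle U_jw_n,w_n\rangle|\ge4\beta^{4^j}.
\end{equation}
The numbers $\nu_j=\tr(U_j^2)$ will satisfy
\begin{equation}\label{eq-HS}
\nu_{j+1}\le\nu_j^2\,\beta^{-4^{j+1}}\Phi^{2^{j+1}}.
\end{equation}

Take $U_0=T^*T$, and suppose that $U=U_j$ has been constructed, with $j<J$. Let $\tr_i$ denote the partial trace over $\cH_i^{\otimes n}$. Apply Lemma~\ref{lm-DR}, with $\tau=\beta^{2\cdot4^j}$, to the two pairs
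$$
\rho_1=\E\,u_nu_n^*,\quad\sigma_1=\tr_2(U^2)/\nu_j
\qquad\text{and}\qquad
\rho_2=\E\,v_nv_n^*,\quad\sigma_2=\tr_1(U^2)/\nu_j.
$$
This gives $Q_1$ and $Q_2$, and we put $Q=Q_1\otimes Q_2$. On the tensor square of $\cH_1^{\otimes n}\otimes\cH_2^{\otimes n}$, let $\Sigma$ exchange the two copies of $\cH_2^{\otimes n}$. It commutes with $Q\otimes Q$. Define
$$
U_{j+1}=(U\otimes U)\,\Sigma\,(Q\otimes Q)(U\otimes U).
$$
This is self-adjoint, and has the form $T_{2n}R_{j+1}$ with $\|R_{j+1}\|\le1$.

To check~\eqref{eq-corr}, note that $(1-Q_i^{1/2})^2\le1-Q_i$, so $\E\|w_n-Q^{1/2}w_n\|\le2\sqrt\tau$. The vector $g=Q^{1/2}Uw_n$ therefore satisfies $\E|\langle g,w_n\rangle|\ge2\beta^{4^j}$. Now
$$
\langle U_{j+1}w_{2n},w_{2n}\rangle=\langle\Sigma(g\otimes g),g\otimes g\rangle
$$
is the sum of the fourth powers of the singular values of $g$, viewed as a matrix. Since $w_n$ is a pure tensor of norm at most $1$, this sum is at least $|\langle g,w_n\rangle|^4$. Jensen's inequality gives~\eqref{eq-corr} for $j+1$.

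To check~\eqref{eq-HS}, write the leftmost factor of $U_{j+1}$ as $(R_j^*\otimes U)(T_n\otimes1)$, and discard the contraction $R_j^*\otimes U$. With $\omega=QU^2Q$, we obtain
$$
\nu_{j+1}\le\tr\bigl((T_n^2\otimes1)\,\Sigma(\omega\otimes\omega)\Sigma\bigr)
=\tr\bigl(T_n^2\,(\tr_2\omega\otimes\tr_1\omega)\bigr).
$$
As $Q_2^2\le1$, we have $\tr_2\omega\le Q_1\tr_2(U^2)Q_1\le\nu_j\rho_1/\tau$. Likewise $\tr_1\omega\le\nu_j\rho_2/\tau$. Thus
$$
\nu_{j+1}\le\nu_j^2\tau^{-2}\tr\bigl(T_n^2(\rho_1\otimes\rho_2)\bigr)
\le\nu_j^2\tau^{-2}\,\E\|T(u\otimes v')\|^{2n},
$$
which implies~\eqref{eq-HS} because $2n\le2^J$.

Finally, $\nu_0\le D$, and~\eqref{eq-corr} shows that $\nu_J\ge\beta^{2\cdot4^J}$. Taking $2^{j+1}$-th roots in~\eqref{eq-HS} and iterating, we find
$$
\beta^{2^{J+1}}\le\nu_J^{2^{-J}}\le D\Phi^J\beta^{-2^{J+1}}.
$$
This proves Theorem~\ref{th-dec}.

\section{Exponential sums, preliminary results}\label{sec-prelim}

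We first verify Definition~\ref{def} in the cases of interest. This is a standard argument on sums of products; compare~\cite{FKM}.

\begin{proposition}\label{pr-diss}
\emph{(1)} For any choice of $m_p\in\Ff_p$, the function $V(t;p)=\Kl_2(m_pt^2;p)$ is dissociated, with absolute constants.

\emph{(2)} If $f\in\Zz[X]$ has degree at least $3$ and is Sidon--Morse in the sense of~\cite{KS}, then $V(t;p)=W_f(t;p)$ is dissociated.
\end{proposition}

\begin{proof}
We may assume that $p$ is large. In (1) we may also assume that $m_p\ne0$, since $|\Kl_2(0;p)|=p^{-1/2}$. Then $V$ is, up to sign, the trace function of a lisse sheaf $\mathcal F$ on $\mathbf G_m$, pure of weight $0$, with bounded rank and Swan conductors. Katz's work gives two further facts. First, the Lie algebra $\mathfrak g$ of the geometric monodromy group is simple and acts irreducibly. Second, wild inertia at infinity acts by the Artin--Schreier characters $\mathcal L_{\psi(vX)}$, for $v$ in a set $\Omega\subset\bar\Ff_p$ with $|\Omega|=\operatorname{rank}\mathcal F\ge2$. In (1), $\mathfrak g=\mathfrak{sl}_2$ and $\Omega=\{\pm2\sqrt{m_p}\}$ (see~\cite[Ch.~4, 10, 11]{K1}). In (2), $\mathfrak g$ is special linear or symplectic, and $\Omega$ is the set of critical values of $f$ (see~\cite[\S\S7.8--7.10]{K2} and~\cite[\S6]{KS}).

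By Schur's lemma, wild inertia acts non-trivially on $\mathfrak g$. Its non-trivial characters there are indexed by a non-empty set $\Omega'\subset(\Omega-\Omega)\smallsetminus\{0\}$. Take $M$ divisible by $(|\Omega|^2)!$.

Let $\mathcal F_i$ be the pullback by $t\mapsto s_it$ of $\mathcal F$ or of its dual, according as $V_i$ is $V$ or $\overline V$. The monodromy Lie algebra of $\bigoplus\mathcal F_i$ is semisimple, and it maps onto that of $\mathcal F_i$ with some kernel $\mathfrak k_i$. If $\mathfrak k_1=\mathfrak k_i$, then the adjoint representations of $\mathcal F_1$ and $\mathcal F_i$ are isomorphic. This gives $s_1\Omega'=s_i\Omega'$, hence $s_1^M=s_i^M$, hence $i=1$. The simple ideal complementary to $\mathfrak k_1$ therefore acts trivially on $\mathcal F_i$ for all $i\ge2$. It acts irreducibly on $\mathcal F_1$, so $\bigotimes\mathcal F_i$ has no geometric coinvariants. Deligne's Riemann Hypothesis and the Euler--Poincar\'e formula now give~\eqref{eq-diss}.
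\end{proof}

Next we record a consequence of the work of Deshouillers and Iwaniec~\cite{DI}.

\begin{lemma}\label{lm-DI}
Let $1\le d,N,Y^{-1}\le x$. Let $(a_n)$ be supported on $n\sim N$, and let $\phi$ be smooth and supported in $[1/10,10]$. For an absolute constant $j_0$, we have
$$
\sum_na_n\sum_{q\equiv0\,(d)}\frac{\Kl_2(\pm n;q)}{\sqrt q}\phi\Bigl(\frac{\sqrt n}{qY}\Bigr)
\lap\|\phi\|_{C^{j_0}}\Bigl(1+\frac{N^{3/2}}{d^2Y}\Bigr)^{7/32}\Bigl(1+\frac Nd\Bigr)^{1/2}\|a\|_2.
$$
\end{lemma}

\begin{proof}
Normalize $\|\phi\|_{C^{j_0}}=1$, and apply the Kuznetsov formula for $\Gamma_0(d)$~\cite[Th.~1]{DI}. By~\cite[Lemma~7.1]{DI}, the Bessel transforms are $\lap(1+|t|)^{-5/2}$ at a real spectral parameter or weight $t$, and $\lap Y^{-2\vartheta_i}$ at an exceptional eigenvalue $1/4-\vartheta_i^2$. By Cauchy--Schwarz and the spectral large sieve~\cite[Th.~2]{DI}, the regular spectrum contributes $\lap(1+N/d)^{1/2}\|a\|_2$.

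The Fourier coefficients $\rho_i(n)$ of an orthonormal basis of exceptional forms satisfy
$$
\sum_iW^{2\vartheta_i}\Bigl|\sum_na_n\rho_i(n)\Bigr|^2\lap\Bigl(1+\frac Nd\Bigr)\|a\|_2^2
\qquad\text{for }0<W\le\max(1,d^2/N^3);
$$
see~\cite[Th.~A]{Pa} for this formulation. We apply this to $(a_n)$ with $W_1=d^2/N^3$, and to the single coefficient $\rho_i(1)$ with $W_2=d^2$. The Kim--Sarnak bound $\vartheta_i\le7/64$~\cite{Kim} gives
$$
Y^{-2\vartheta_i}\le(W_1W_2)^{\vartheta_i}\Bigl(1+\frac1{Y\sqrt{W_1W_2}}\Bigr)^{7/32},
$$
and Cauchy--Schwarz completes the proof.
\end{proof}

Averaging over $k$ pushes the level of distribution slightly beyond $1/2$.

\begin{proposition}\label{pr-I}
Fix $m\ne0$. There is an absolute constant $\kappa>0$ such that, for $1\le K\le x^{1/4}$, $|\xi_k|\le1$ and $D=x^{1/2}K^{1/18}$,
$$
\sum_{d\le D}\max_{y\le x}\Bigl|\sum_{k\le K}\xi_k\sum_{\substack{q\le y\\ d\mid q}}\Kl_2(mk^2;q)\Bigr|\lap xK^{1-\kappa}.
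$$
\end{proposition}

\begin{proof}
Let $1\le\Delta\le K$. We approximate the indicator function of $q\le y$ by a sum of $O(\log x)$ functions $w(q/Q)$, where $x^{1/2}\le Q\le x$, and $w$ is supported in $[1,4]$ with $w^{(i)}\ll_i\Delta^i$. The error is bounded, and is supported on $q\le4x^{1/2}$ and on $|q-y|\le x/\Delta$. By Weil's bound it contributes $\lap Kx/\Delta$ in total.

Split $n=|m|k^2$ into ranges $n\sim N$, and put $Y=\sqrt N/Q$. We may insert a factor $\phi_0(\sqrt n/qY)$, where $\phi_0$ is a fixed bump function equal to $1$ on $[1/4,2]$. Apply Mellin inversion to $\sqrt t\,w(t)$, and use
$$
(q/Q)^{-i\tau}=(\sqrt n/qY)^{i\tau}(n/N)^{-i\tau/2}.
$$
Lemma~\ref{lm-DI} then bounds the smoothed sum for each $d\le D$ by
$$
\lap\Delta^{O(1)}(xK)^{1/2}\Bigl(\frac{x^{1/2}K}d\Bigr)^{7/16}\Bigl(1+\frac K{\sqrt d}\Bigr).
$$
As $K\le D^{1/2}$, the sum over $d$ is $\lap\Delta^{O(1)}xK^{31/32}$. We take $\Delta$ to be a small power of~$K$.
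\end{proof}

\section{Proof of Theorem~\ref{th-main}}\label{sec-main}

In this section we assume Theorem~\ref{th-three}. Put $K=x^\eps$ and $Z=K^{1/36}$. Choose $\theta\le\eps/2000$ so small that at most $\eta K/2$ integers up to $K$ lie outside $\mathcal K_\theta$. Let $g_j$ be the indicator function of the squarefree integers with $j$ prime factors, with $g_j=0$ for $j<0$. We shall find $\delta_1=\delta_1(\eps,\theta)>0$ such that
\begin{equation}\label{eq-goal}
\sum_{k\le K}\xi_k\sum_{q\le x}g_j(q)\Kl_2(mk^2;q)\ll Kx^{1-\delta_1},
\end{equation}
uniformly for $j\ge1$ and for $|\xi_k|\le1$ supported on $\mathcal K_\theta$. Only $O(\log x)$ values of $j$ occur, and $\mu=\sum_j(-1)^jg_j$. The theorem then follows from Markov's inequality, with $\delta=\delta_1/3$.

Let $\lambda=g_{j-1}*\mu$, and define
\begin{align*}
w_1(q)&=\sum_{\substack{d\mid q,\ d\le Zx^{1/2}\\P^+(d)^2<q}}\lambda(d),\\
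w_2(q)&=\sum_{n,e\le Z}\bigl(g_{j-1}(n)-g_{j-2}(n)\bigr)\mu(e)\,\#\{p:\ npe\mid q,\ np^2<q<n^2p^2\}.
\end{align*}

\begin{lemma}\label{lm-sieve}
Suppose that $x^{9/10}\le q\le x$, and that $q$ is not divisible by the square of a prime greater than $Z$. Then either $g_j(q)=w_1(q)+w_2(q)$, or $q=abc$ with $Z<a,b,c\le x^{1/2}$.
\end{lemma}

\begin{proof}
Suppose first that $q=q'P$ with $P>\sqrt q$ prime. The divisors counted by $w_1$ are those of $q'$, so $w_1(q)=g_{j-1}(q')=g_j(q)$. A term of $w_2(q)$ would have $np\mid q'$ and $np>\sqrt q$, which is impossible. So $w_2(q)=0$.

Otherwise $P^+(q)<\sqrt q$. Start with three factors equal to $1$. Go through the prime factors of $q$ in decreasing order, with multiplicity, and multiply each into the currently smallest factor. This gives $q=abc$ with $a\le b\le c$. A composite factor is at most $a^2$: before it received its last prime it was at most $a$, and it was at least as large as that prime. Whether $c$ is prime or composite, it follows that $c\le ab$, that is, $c\le\sqrt q$. We are therefore done if $a>Z$.

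Assume that $a\le Z$. If $b$ or $c$ were not prime, we would have $b\le a^2$ and $q\le a^2b^2\le Z^6$, which is false. So $b$ and $c$ are primes. We have $b\ge\sqrt q/Z>Z$, and hence $b<c<ab$. Also $ac\le Zx^{1/2}<bc$. Thus $w_1$ counts the divisors of $ab$ or of $ac$, and
$$
w_1(q)=2g_{j-2}(a)-g_{j-1}(a).
$$
In $w_2(q)$ we must have $p\in\{b,c\}$ and $ne\mid a$. The sum over $e$ forces $n=a$, and the inequalities then hold exactly for $p=b$. So $w_2(q)=g_{j-1}(a)-g_{j-2}(a)$, and $w_1(q)+w_2(q)=g_{j-2}(a)=g_j(q)$.
\end{proof}

Both $w_1$ and $w_2$ are combinations of indicator functions of the multiples of some $d\le Z^2x^{1/2}$ in an interval, and each $d$ has total weight $\lap1$. By Proposition~\ref{pr-I}, they contribute $\lap xK^{1-\kappa}$ to~\eqref{eq-goal}.

It remains to treat $g_j-w_1-w_2$, which is $\lap1$. The terms $q<x^{9/10}$ are negligible. For each $k$ write $q=q_0q_1$, where $q_1$ is the product of the primes $p\,\|\,q$ that do not divide $k$. Let $1\le\Delta\le x^\theta$. By Rankin's trick, the number of $q\le x$ with $q_0>\Delta$ is
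$$
\ll x\Delta^{-1/3}\prod_{p\mid k}(1-p^{-2/3})^{-1}\lap x\Delta^{-1/3}.
$$
If $q_0\le\Delta$ and $g_j(q)\ne w_1(q)+w_2(q)$, then Lemma~\ref{lm-sieve} shows that $q_1\in\mathcal Q_\theta$, because $Z/\Delta\ge x^{30\theta}$.

Fix $q_0\le\Delta$ and the reduced class of $q_1$ modulo $q_0$. In the factorization
$$
\Kl_2(mk^2;q)=\Kl_2(m\bar q_1^2k^2;q_0)\Kl_2(m\bar q_0^2k^2;q_1),
$$
the first factor depends only on $k$. So does the requirement that every prime $p\,\|\,q_0$ divide $k$. We absorb both into $\xi_k$. The second factor, restricted to squarefree $q_1$ coprime to $k$, is $V(k;q_1)$ for a function $V$ as in Proposition~\ref{pr-diss}~(1). By Theorem~\ref{th-three}, the left side of~\eqref{eq-goal} is
$$
\lap Kx\bigl(K^{-\kappa}+x^{-1/10}+\Delta^{-1/3}+\Delta^2x^{-\delta(\theta)}\bigr).
$$
Taking $\Delta$ to be a small power of $x$ proves~\eqref{eq-goal}.

\section{Moduli with three factors: proof of Theorem~\ref{th-three}}\label{sec-three}

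The following notation is used up to the end of Section~\ref{sec-bal}. Let $V$ be dissociated, and fix $\eps>0$. Let $A,B,C,H,S$ be powers of $2$ with
$$
A\le B\le C,\qquad X=ABC\le x,\qquad x^\eps\le H,S\le x.
$$
Put $J=\lceil60/\eps\rceil$ and $r=2^J+\lceil1/\eps\rceil$. For $\bs$ uniformly distributed in $\{1,\ldots,S\}^{2r}$, define
$$
F_\bs(t;q)=\prod_{i=1}^rV(s_it;q)\overline{V(s_{r+i}t;q)},\qquad
\Lambda(\bs)=\sum_{h\le H}\Bigl|\sum_{a\sim A,\,b\sim B,\,c\sim C}F_\bs(h;abc)\Bigr|.
$$
The function $F_\bs$ is twisted-multiplicative and $\lap1$. We choose numbers $\zeta_h=\zeta_h(\bs)$ of modulus $1$ such that $\Lambda(\bs)=\sum_h\zeta_h\sum_{a,b,c}F_\bs(h;abc)$.

\begin{proposition}\label{pr-unbal}
If $HB\le C\le H^{1/2}AB$, then $\E\Lambda(\bs)\ll HXx^{-\delta}$ for some $\delta=\delta(\eps)>0$.
\end{proposition}

\begin{proposition}\label{pr-bal}
If $C\le H^{1/4}B$ and $A\ge H^{28}$, then $\E\Lambda(\bs)\lap H^{7/8}X$.
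\end{proposition}

By H\"older's inequality, any coefficients $|\xi(s,h)|\le1$ satisfy
\begin{equation}\label{eq-holder}
\sum_{a,b,c}\sum_{h\le H}\Bigl|\sum_{s\le S}\xi(s,h)V(sh;abc)\Bigr|\le SHX\Bigl(\frac{\E\Lambda(\bs)}{HX}\Bigr)^{1/2r}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{th-three}]
For each $k\in\mathcal K_\theta$ fix a factorization $k=n\ell_1\ell_2$, with primes $\ell_1\in(x^{\theta^4},x^{\theta^3}]$ and $\ell_2\in(x^{\theta^2},x^\theta]$. Split into ranges $L_i/2<\ell_i\le L_i$, with $L_i$ a power of $2$, and fix $n\le4K/L_1L_2$. The function $V(nt;q)$ is dissociated with the same constants as $V$. It is therefore enough to prove that
$$
\sum_{a\sim A,\,b\sim B,\,c\sim C}\Bigl|\sum_{\ell_1\le L_1,\,\ell_2\le L_2}\xi(\ell_1,\ell_2)V(\ell_1\ell_2;abc)\Bigr|\ll L_1L_2x^{1-\delta}
$$
when $|\xi|\le1$, $x^{30\theta}/2\le A\le B\le C\le x^{1/2}$ and $X\le x$.

This is trivial if $X\le xL_1^{-1/2}$. Otherwise $C^2\le x\le L_1^{1/2}X$, so $C\le L_1^{1/2}AB$. Take $\eps=\theta^4$. If $C\ge L_1B$, we use~\eqref{eq-holder} and Proposition~\ref{pr-unbal} with $(H,S)=(L_1,L_2)$. If $C<L_1B$, we use~\eqref{eq-holder} and Proposition~\ref{pr-bal} with $(H,S)=(L_2,L_1)$. This is allowed because $L_1\le L_2^{1/4}$ and $A\ge L_2^{28}$.
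\end{proof}

Both propositions use~\eqref{eq-diss} in the same way. Call a pair $(\bs,\bs')$ \emph{typical} if some integer occurs exactly once among its $4r$ entries. An atypical pair has at most $2r$ distinct entries, so independent $\bs,\bs'$ are atypical with probability $O(S^{-2r})$. For a typical pair, list the entries as $s_1,\ldots,s_{4r}$, with $s_1$ occurring once, and put
$$
\Pi=\prod_is_i\prod_{i\ge2}(s_1^M-s_i^M).
$$
Then $0<|\Pi|\le x^{O(1)}$, and~\eqref{eq-diss} applies at each prime $p\nmid\Pi$. The Chinese Remainder Theorem gives, for typical pairs,
\begin{equation}\label{eq-orth}
\sum_{b\sim B}\Bigl|\sum_{t\bmod b}\overline{F_\bs(t;b)}F_{\bs'}(t;b)\Bigr|\lap\sum_{b\sim B}\sqrt{b\,(b,\Pi)}\lap B^{3/2}.
\end{equation}

Let $\cR_A\subset\Qq/\Zz$ be the set of reduced fractions $t/a$ with $a\sim A$, and write $F_\bs(t/a)=F_\bs(t;a)$. This set has $O(A^2)$ elements, which are spaced at least $(2A)^{-2}$ apart.

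\section{Unbalanced moduli}\label{sec-unbal}

We now prove Proposition~\ref{pr-unbal}. Its hypotheses imply that $A\ge H^{1/2}$ and $X/H\ge AB^2$. Define $\Delta$ by $\Delta^{13}=x^{2^{-J-3}}$.

\subsection{Eliminating the largest factor}

If $abc$ is squarefree and coprime to $h$, then
$$
F_\bs(h;abc)=F_\bs\Bigl(\frac{h\overline{bc}}a\Bigr)F_\bs\Bigl(\frac{h\overline{ac}}b\Bigr)F_\bs\Bigl(\frac{h\overline{ab}}c\Bigr),
$$
and the three fractions add up to $h/abc$ modulo $1$. We shall apply Cauchy--Schwarz with the third fraction outside.

Let $\bh=(h_0,h_1)\in\{1,\ldots,H\}^2$. An \emph{$\bh$-link} is a tuple $(a_0,b_0,a_1,b_1,c)$, with $a_i\sim A$, $b_i\sim B$ and $c\sim C$, such that $a_0b_1c$ is squarefree and coprime to $h_0$, $a_1b_0c$ is squarefree and coprime to $h_1$, and
$$
h_0a_1b_0-h_1a_0b_1=lc
$$
for some integer $l$. Its \emph{source} and \emph{target} are the elements
$$
(\alpha_0,\beta_0)=\Bigl(\frac{h_0\overline{b_1c}}{a_0},\frac{h_1\overline{a_1c}}{b_0}\Bigr),\qquad
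(\alpha_1,\beta_1)=\Bigl(\frac{h_1\overline{b_0c}}{a_1},\frac{h_0\overline{a_0c}}{b_1}\Bigr)
$$
of $\cR_A\times\cR_B$. Modulo $1$ we have
\begin{equation}\label{eq-cons}
(\alpha_0-\beta_0)-(\alpha_1-\beta_1)=\frac{h_0}{a_0b_1c}-\frac{h_1}{a_1b_0c}=\frac l{a_0b_0a_1b_1},
\end{equation}
and the last number has absolute value at most $H/X<1/2$. With $f(\alpha,\beta)=F_\bs(\alpha)\overline{F_\bs(\beta)}$, Cauchy--Schwarz gives
\begin{equation}\label{eq-CS}
\Lambda(\bs)^2\lap C^2\sum_\bh\zeta_{h_0}\bar\zeta_{h_1}\sum_{\bh\text{-links}}f(\alpha_0,\beta_0)\overline{f(\alpha_1,\beta_1)}.
\end{equation}

Call a link \emph{regular} if $|l|>H^{1/4}$ and $(h_0a_1b_0,h_1a_0b_1)\le\Delta$. We count the irregular links, for all $\bh$ together. Since $h_0,a_1,b_0,c,l$ determine $h_1a_0b_1$, there are $\lap H^{5/4}X\le H^{7/4}(AB)^2$ links with $|l|\le H^{1/4}$. There are $O((HAB)^2/\Delta)$ pairs of integers up to $4HAB$ with greatest common divisor exceeding $\Delta$, and each pair arises from $\lap1$ links with $l\ne0$. So the number of irregular links is
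\begin{equation}\label{eq-irreg}
\lap(HAB)^2(H^{-1/4}+\Delta^{-1}).
\end{equation}

\subsection{Links with a common source}

For fixed $\bh$ there are $\lap(AB)^2$ regular links, which is about the size of $\cR_A\times\cR_B$. The next lemma shows that a link is almost determined by its source.

\begin{lemma}\label{lm-count}
For each $\bh$, the number of ordered pairs of regular $\bh$-links with the same source is $\lap\Delta^{11}(AB)^2$.
\end{lemma}

\begin{proof}
We use two elementary facts. First, a congruence $ht^2\equiv\rho\pmod l$, with $0<|l|\le x$, has $\lap(\rho,l)$ solutions modulo $l$. Second, a sublattice of $\Zz^2$ of index $I$ has $O(\Delta(1+B^2/I))$ points in $[1,2B]^2$ whose coordinates have greatest common divisor at most $\Delta$. Indeed, each ray from the origin carries at most $\Delta$ such points, and points on consecutive rays span, with the origin, non-overlapping triangles of area at least $I/2$.

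Write the two links as $(a_0,b_0,a_i,b_i,c_i)$ for $i=1,2$, so that
\begin{equation}\label{eq-li}
l_ic_i=h_0a_ib_0-h_1a_0b_i.
\end{equation}
Since $C\ge HB$, we may assume that $0<|l_1|\le|l_2|\le4A$. Regularity implies that
\begin{equation}\label{eq-gcd}
(l_i,h_0a_ib_0),\quad(l_i,h_1a_0b_i),\quad(a_0,b_0),\quad(b_0,b_i)\quad\text{are at most }\Delta.
\end{equation}
Equality of the sources means that $a_0\mid b_1c_1-b_2c_2$ and $b_0\mid a_1c_1-a_2c_2$. With $W=l_2a_1b_1-l_1a_2b_2$, we obtain from~\eqref{eq-li} the identities
\begin{align*}
l_1l_2(b_1c_1-b_2c_2)&=h_0b_0W-h_1a_0(l_2b_1^2-l_1b_2^2),\\
l_1l_2(a_1c_1-a_2c_2)&=h_0b_0(l_2a_1^2-l_1a_2^2)-h_1a_0W.
\end{align*}
Write $a_0=ga$ and $b_0=gb$, where $g=(a_0,b_0)$. As $(h_0,a_0)=(h_1,b_0)=1$, the first identity gives $a\mid W$ and the second gives $b\mid W$. Dividing the second identity by $b_0$, we find an integer $j$ such that
\begin{align}
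l_2a_1b_1-l_1a_2b_2&=jab,\label{eq-lin}\\
h_0(l_2a_1^2-l_1a_2^2)&\equiv h_1ja^2\pmod{l_1l_2}.\label{eq-quad}
\end{align}
The congruence~\eqref{eq-quad} involves none of $b_0,b_1,b_2$, while~\eqref{eq-lin} is linear in them.

If $j=0$, the first link determines the ratio $a_2b_2/l_2$. Since $(l_2,a_2b_2)\le\Delta^2$, there are $\lap\Delta^2$ choices for the second link, which is acceptable.

Suppose that $j\ne0$. Write $l_i=dl_i'$, where $d=(l_1,l_2)$. By~\eqref{eq-quad}, $n=h_1ja^2/d$ is a non-zero integer. Fix $d$ and $l_2'$, and choose $a_0$ and $g$ in $\lap A$ ways. We choose the remaining variables in four steps.

\emph{Step 1.} By~\eqref{eq-lin}, $|j|\le8\Delta^2|l_2|$. Also $j$ is a multiple of $d/(d,h_1a^2)\ge d/\Delta^2$. So there are $O(\Delta^4|l_2'|)$ choices for $j$, each of which determines~$n$.

\emph{Step 2.} Choose $a_1$. The congruence~\eqref{eq-quad} becomes
\begin{equation}\label{eq-quad2}
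h_0l_2'a_1^2-n\equiv h_0l_1'a_2^2\pmod{l_1'l_2}.
\end{equation}
If the left side is non-zero, then $l_1'$ is one of its divisors. If it is zero, then $l_2\mid h_0a_2^2$, and $|l_1'|\le|l_2|\le\Delta^2$ by~\eqref{eq-gcd}. So there are $\lap\Delta^2$ choices for $l_1'$.

\emph{Step 3.} Now~\eqref{eq-quad2} determines $h_0a_2^2$ modulo $l_2$, and $(h_0a_2^2,l_2)\le\Delta^2$. As $|l_2|\le4A$, there are $\lap\Delta^2A/|l_2|$ choices for $a_2$.

\emph{Step 4.} Multiplying~\eqref{eq-lin} by $h_1a/d$, we see that
$$
nb+h_1al_1'a_2b_2\equiv0\pmod{l_2'a_1}.
$$
Since $(l_2',h_1al_1'a_2)\le\Delta^2$, this confines the point with coordinates $b,b_2$ to a lattice of index at least $|l_2'|A/(\Delta^2(a_1,n))$. The coordinates have greatest common divisor at most $\Delta$, and $|l_2'|A\le4B^2$. So there are $O(\Delta^3(a_1,n)B^2/(|l_2'|A))$ choices for $b$ and $b_2$. Then~\eqref{eq-lin} determines $b_1$, and~\eqref{eq-li} determines $c_1$ and $c_2$.

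Since $\sum_{a_1\sim A}(a_1,n)\lap A$, the total is
$$
\lap\Delta^{11}\sum_{1\le d,|l_2'|\le4A}A\cdot|l_2'|\cdot A\cdot\frac A{d|l_2'|}\cdot\frac{B^2}{|l_2'|A}\lap\Delta^{11}(AB)^2,
$$
as required.
\end{proof}

Call a regular $\bh$-link \emph{good} if at most $\Delta^{12}$ regular $\bh$-links have its source, and at most $\Delta^{12}$ have its target. Exchanging the indices $0$ and $1$ exchanges sources and targets. Lemma~\ref{lm-count} therefore shows that, for each $\bh$, only $\lap(AB)^2/\Delta$ regular links fail to be good.

Let $T_\bh$ be the matrix indexed by $\cR_A\times\cR_B$ whose $(w',w)$ entry is $\Delta^{-12}$ times the number of good $\bh$-links with source $w$ and target $w'$. Its row and column sums are at most $1$, so $\|T_\bh\|\le1$. Put
$$
Y(\bs,\bs')=\frac1{H^2AB}\Bigl\|\sum_\bh\zeta_{h_0}(\bs)\overline{\zeta_{h_1}(\bs)}\;T_\bh(F_\bs\otimes\overline{F_{\bs'}})\Bigr\|,
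$$
where the norm is that of $\ell^2(\cR_A\times\cR_B)$. Since $\|f\|\lap AB$, it follows from~\eqref{eq-CS} and~\eqref{eq-irreg} that
\begin{equation}\label{eq-red}
\Bigl(\frac{\Lambda(\bs)}{HX}\Bigr)^2\lap\Delta^{12}Y(\bs,\bs)+\Delta^{-1}+H^{-1/4}.
\end{equation}

\subsection{The decoupled sum}

\begin{lemma}\label{lm-conc}
For each fixed $\bs$, the probability over $\bs'$ that $Y(\bs,\bs')>H^{-1/20}$ is at most $xS^{-r}$.
\end{lemma}

\begin{proof}
Let $P=H^{-2}\sum_\bh T_\bh$. We first show that its entries are at most $2H^{-1/4}$. The source and target of a link determine $a_0,b_0,a_1,b_1$, and also $l$, by~\eqref{eq-cons}. Given $h_0$, the congruence $h_1a_0b_1\equiv h_0a_1b_0\pmod l$ leaves at most $1+H\Delta/|l|$ values of $h_1$, and then $c$ is determined. The claim follows because $|l|>H^{1/4}$.

The symmetric matrix $R=P^*P$ thus has non-negative entries at most $2H^{-1/4}$, and row sums at most $1$. By~\eqref{eq-cons}, its entry at $w=(\alpha,\beta)$, $w'=(\alpha',\beta')$ vanishes unless
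\begin{equation}\label{eq-supp}
\|\alpha-\alpha'-\beta+\beta'\|_{\mathbf R/\Zz}\le2H/X.
\end{equation}

Suppose that the event $\mathcal A$ in the statement has probability greater than $xS^{-r}$. Put
$$
\Gamma(\beta,\beta')=\E\bigl(\overline{F_{\bs'}(\beta)}F_{\bs'}(\beta')\mid\mathcal A\bigr).
$$
Expand the square of the norm defining $Y$, average over $\mathcal A$, and bound the factors depending on $\bs$ trivially. By Cauchy--Schwarz, we obtain
\begin{equation}\label{eq-Y}
(AB)^2\,\E(Y^2\mid\mathcal A)\lap\sum_{w,w'}R(w,w')|\Gamma(\beta,\beta')|\ll AB\,H^{-1/8}\,\Xi^{1/2},
\end{equation}
where $\Xi$ is the sum of $|\Gamma(\beta,\beta')|^2$ over all $\alpha,\alpha',\beta,\beta'$ satisfying~\eqref{eq-supp}.

Let $N=\lfloor X/4H\rfloor$, so that $N\gg AB^2$. Majorizing the condition~\eqref{eq-supp} by a multiple of the Fej\'er kernel gives
$$
\Xi\ll\frac1N\sum_{|t|<N}\Bigl|\sum_{\alpha\in\cR_A}e(t\alpha)\Bigr|^2\Psi(t),\qquad
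\Psi(t)=\E\Bigl|\sum_{\beta\in\cR_B}\overline{F_{\bs'}(\beta)}F_{\bs''}(\beta)e(-t\beta)\Bigr|^2,
$$
where $\bs'$ and $\bs''$ are independent and uniformly distributed in $\mathcal A$. Such a pair is atypical with probability $O(x^{-2})$, so~\eqref{eq-orth} gives $\Psi(0)\lap B^3$. For $t\ne0$, the sum over $\alpha$ is a sum of Ramanujan sums, and is bounded by $\sum_{a\sim A}(a,t)\lap A$. The large sieve gives $\sum_{|t|<N}\Psi(t)\lap(N+B^2)B^2$. Hence
$$
\Xi\lap\frac{A^4B^3+A^2B^2(N+B^2)}N\ll(AB)^2.
$$
Now~\eqref{eq-Y} yields $H^{-1/10}\lap H^{-1/8}$, which is false for large $x$.
\end{proof}

To finish, we apply Theorem~\ref{th-dec} with $\cH_1=\mathbf C^{H^2}\otimes\ell^2(\cR_A)$ and $\cH_2=\ell^2(\cR_B)$, so that $D\ll(HAB)^2\le x^2$. An element of $\cH_1\otimes\cH_2$ is a family $(f_\bh)$ of functions on $\cR_A\times\cR_B$, and we set
$$
T((f_\bh))=\frac1H\sum_\bh T_\bh f_\bh.
$$
This map has norm at most $1$, by Cauchy--Schwarz. Take
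$$
u_\bs=\frac{(\zeta_{h_0}(\bs)\overline{\zeta_{h_1}(\bs)}F_\bs)_\bh}{LHA},\qquad v_\bs=\frac{\overline{F_\bs}}{LB},
$$
where $1\le L\lap1$ is chosen so that all these vectors have norm at most $1$. Then $\|T(u_\bs\otimes v_{\bs'})\|=L^{-2}Y(\bs,\bs')$. By Lemma~\ref{lm-conc} and the choice of $r$,
$$
\Phi\le H^{-1/20}+(xS^{-r})^{2^{-J}}\le2x^{-\eps/20}.
$$
The choice of $J$ gives $D\Phi^J\ll x^{-1}$. Theorem~\ref{th-dec} therefore implies that
$$
\E Y(\bs,\bs)\lap x^{-2^{-J-3}}=\Delta^{-13}.
$$
Inserting this in~\eqref{eq-red} proves Proposition~\ref{pr-unbal}.

\section{Balanced moduli}\label{sec-bal}

We turn to Proposition~\ref{pr-bal}. Here we can eliminate both $b$ and $c$, and find the cancellation modulo $a$.

For $a\sim A$, define a matrix $G_a$ with rows indexed by $\cR_B$ and columns indexed by $\cR_C$. Let $\beta$ and $\gamma$ have denominators $b$ and $c$. If $\beta+\gamma=h/bc$ modulo $1$ for some $1\le h\le H$, and $abc$ is squarefree and coprime to $h$, put
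$$
G_a(\beta,\gamma)=\zeta_hF_\bs(h\overline{bc};a).
$$
Otherwise put $G_a(\beta,\gamma)=0$. In the first case $h$ is unique, $\beta=h\bar c/b$ and $\gamma=h\bar b/c$. The other two factors of $F_\bs(h;abc)$ thus depend only on $(a,\beta)$ and on $(a,\gamma)$, respectively.

The matrix $G_a$ has at most $HBC$ non-zero entries. By the spacing of fractions, $O(HC/B)$ of them lie in any row and $O(H)$ in any column. For the same reason $N_a=G_aG_a^*$ has $O(HB^2)$ non-zero entries. Two applications of Cauchy--Schwarz give
$$
\Lambda(\bs)^4\lap\Bigl(AC^2\sum_a\sum_{\beta,\beta'}|N_a(\beta,\beta')|\Bigr)^2\ll A^3B^2C^4H\sum_a\tr(N_a^2).
$$
It is enough to show that
\begin{equation}\label{eq-four}
\E\sum_a\tr(N_a^2)\lap AC^2H^2,
\end{equation}
since then $\E\Lambda(\bs)^4\lap X^4H^3(C/B)^2\le X^4H^{7/2}$.

We have
$$
\tr(N_a^2)=\sum_{\beta,\beta',\gamma,\gamma'}G_a(\beta,\gamma)\overline{G_a(\beta',\gamma)}\,\overline{G_a(\beta,\gamma')}G_a(\beta',\gamma').
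$$
There are $O(H^2C^2)$ non-zero terms with $\beta=\beta'$ or $\gamma=\gamma'$, which is acceptable. For any other non-zero term, let $b,b',c,c'$ be the denominators, and let $h_1,\ldots,h_4$ be the values of $h$ in the four factors. Computing $\beta-\beta'$ and $\gamma-\gamma'$ shows that
\begin{equation}\label{eq-type}
h_1b'=h_2b+nc,\qquad h_1c'=h_3c+n'b,
\end{equation}
with integers $0<|n|\le2H$ and $0<|n'|\le2H^{5/4}$. Call $(h_1,\ldots,h_4,n,n')$ the \emph{type} of the term. There are $O(H^7)$ types, and a term of given type is determined by $a$, $b$ and $c$.

Fix a type. We need only consider squarefree $a$ coprime to $h_1\cdots h_4$. Put $t=h_1\overline{bc}$ and $z=c\bar b$ modulo $a$. By~\eqref{eq-type}, the four arguments of $F_\bs$ are $tR_i(z)$, where
$$
R_1=1,\quad R_2=\frac{h_2}{h_2+nz},\quad R_3=\frac{h_3}{h_3+n'/z},\quad R_4=\frac{h_1h_4}{(h_2+nz)(h_3+n'/z)}.
$$
The expectation of the term is
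$$
\phi_a(t,z)=\E\Bigl(\zeta_{h_1}\bar\zeta_{h_2}\bar\zeta_{h_3}\zeta_{h_4}F_\bs(t;a)\overline{F_\bs(tR_2(z);a)}\,\overline{F_\bs(tR_3(z);a)}F_\bs(tR_4(z);a)\Bigr).
$$
Below, $t$ and $z$ run over the units modulo $a$ for which the denominators of the $R_i$ are units. The pair $(t,z)$ determines $b^2$ and $c\bar b$ modulo $a$. Since $A\le B\le C$, it arises from $\lap BC/A^2$ pairs $(b,c)$. The contribution of our type to~\eqref{eq-four} is therefore
\begin{equation}\label{eq-typesum}
\lap\frac{BC}{A^2}\sum_{a,t,z}|\phi_a(t,z)|\ll\frac{BC}{A^{1/2}}\Bigl(\sum_{a,t,z}|\phi_a(t,z)|^2\Bigr)^{1/2}.
\end{equation}

Expand the square using independent copies $\bs,\bs'$. Atypical pairs contribute $\lap A^3S^{-2r}\le A^{5/2}$. For a typical pair, the sum over $t$ and $z$ factors over the primes $p\mid a$, and each local factor is $O(p^2)$. Suppose that $p\nmid\Pi nn'$. Then $R_2,R_3,R_4$ are non-constant rational functions of degree at most $2$ over $\Ff_p$. For all but $O(1)$ values of $z$, we thus have
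$$
s_1^M\ne(s_jR_i(z))^M\qquad\text{for all }(i,j)\ne(1,1),
$$
and~\eqref{eq-diss} applies to the sum over $t$. The local factor at such a prime is $O(p^{3/2})$. A typical pair therefore contributes
$$
\lap\sum_{a\sim A}a^{3/2}(a,\Pi nn')^{1/2}\lap A^{5/2}.
$$
So~\eqref{eq-typesum} is $\lap XA^{-1/4}\le XH^{-7}$. Summing over the types gives $\lap X\le AC^2$. This proves~\eqref{eq-four}, and completes the proofs of Theorems~\ref{th-three} and~\ref{th-main}.

\section{Remarks on the method}\label{sec-rem}

Definition~\ref{def} alone cannot give cancellation over prime moduli. Redefining $V(t;p)$ to be $1$ for $1\le t\le\sqrt p$ changes only the constants in~\eqref{eq-diss}, yet it destroys all cancellation in $\sum_{p\le x}V(k;p)$ for $k\le x^{1/4}$. Some input linking different primes is therefore necessary, and for us this is Proposition~\ref{pr-I}. We do not know an analogue of that proposition for the higher symmetric powers of Kloosterman sums. We thus obtain only the first moment in the horizontal Sato--Tate conjecture, and we do not obtain sign changes at primes.

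The factorization $k=n\ell_1\ell_2$ plays two roles in Section~\ref{sec-unbal}. One factor supplies the many operators $T_\bh$, and the other supplies the many functions $F_\bs$. We can say nothing about frequencies $k$ with no suitable factorization. This is why the exceptional set in Theorem~\ref{th-main} has size $\eta x^\eps$, rather than a smaller power of $x$, and why the case $k=1$ remains open.

\begin{thebibliography}{99}

\bibitem{BM} B. Barak and A. Moitra, \emph{Noisy tensor completion via the sum-of-squares hierarchy}, Proc. 29th Conference on Learning Theory, 2016.

\bibitem{BH} F. Brand\~ao and A. Harrow, \emph{Quantum de Finetti theorems under local measurements with applications}, Comm. Math. Phys. 353 (2017).

\bibitem{DR} N. Datta and R. Renner, \emph{Smooth entropies and the quantum information spectrum}, IEEE Trans. Inform. Theory 55 (2009).

\bibitem{DI} J.-M. Deshouillers and H. Iwaniec, \emph{Kloosterman sums and Fourier coefficients of cusp forms}, Invent. Math. 70 (1982).

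\bibitem{DM} S. Drappeau and J. Maynard, \emph{Sign changes of Kloosterman sums and exceptional characters}, Proc. Amer. Math. Soc. 147 (2019).

\bibitem{DFI} W. Duke, J. Friedlander and H. Iwaniec, \emph{Equidistribution of roots of a quadratic congruence to prime moduli}, Ann. of Math. 141 (1995).

\bibitem{FKM} \'E. Fouvry, E. Kowalski and Ph. Michel, \emph{A study in sums of products}, Phil. Trans. Roy. Soc. A 373 (2015).

\bibitem{FKMRRS} \'E. Fouvry, E. Kowalski, Ph. Michel, C. Raju, J. Rivat and K. Soundararajan, \emph{On short sums of trace functions}, Ann. Inst. Fourier 67 (2017).

\bibitem{FM1} \'E. Fouvry and Ph. Michel, \emph{Sommes de modules de sommes d'exponentielles}, Pacific J. Math. 209 (2003).

\bibitem{FM2} \'E. Fouvry and Ph. Michel, \emph{Sur le changement de signe des sommes de Kloosterman}, Ann. of Math. 165 (2007).

\bibitem{HBP} D. R. Heath-Brown and S. J. Patterson, \emph{The distribution of Kummer sums at prime arguments}, J. reine angew. Math. 310 (1979).

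\bibitem{Ho} C. Hooley, \emph{On the distribution of the roots of polynomial congruences}, Mathematika 11 (1964).

\bibitem{K1} N. M. Katz, \emph{Gauss sums, Kloosterman sums, and monodromy groups}, Ann. of Math. Studies 116, 1988.

\bibitem{K2} N. M. Katz, \emph{Exponential sums and differential equations}, Ann. of Math. Studies 124, 1990.

\bibitem{Kim} H. Kim, \emph{Functoriality for the exterior square of $\mathrm{GL}_4$ and the symmetric fourth of $\mathrm{GL}_2$}, with Appendix~2 by H. Kim and P. Sarnak, J. Amer. Math. Soc. 16 (2003).

\bibitem{KS} E. Kowalski and K. Soundararajan, \emph{Exponential sums, twisted multiplicativity and moments}, arXiv preprint, 2021.

\bibitem{LZ} H. Li and M. Zhong, \emph{A weighted first moment of Kloosterman sums over products of three distinct primes}, arXiv:2612.43500.

\bibitem{Pa} A. Pascadi, \emph{Large sieve inequalities for exceptional Maass forms and the greatest prime factor of $n^2+1$}, arXiv:2404.04239.

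\bibitem{RLD} B. Regula, L. Lami and N. Datta, \emph{Tight relations and equivalences between smooth relative entropies}, arXiv:2501.12447.

\bibitem{Sh} I. E. Shparlinski, \emph{Distribution of modular inverses and multiples of small integers and the Sato--Tate conjecture on average}, Michigan Math. J. 56 (2008).

\bibitem{Xi} P. Xi, \emph{Horizontal moments of Kloosterman sums and a density version of sieves}, arXiv:2610.11083.

\end{thebibliography}

\end{document}
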